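# Every tropical curve is algebraic up to a multiple

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K$ be an algebraically closed field with a nontrivial valuation $\operatorname{val}:K^*\to\mathbb R$. A *tropical curve* in $\mathbb R^n$ is a finite, balanced, one-dimensional polyhedral complex with rational slopes, positive integer weights, and vertices in $\operatorname{val}(K^*)^n$. Every algebraic curve in $(K^*)^n$ tropicalizes to one [MS]. The realizability problem asks for a converse. Birkmeyer and Gathmann [BG] start from this problem and solve its relative version for curves in a plane by an algorithm.

The best previous results are as follows.

- Plane tropical curves are realizable [Mi]. So are curves of genus zero [NS, Sp] and large classes of non-superabundant curves [Ni, CFPU].
- In $\mathbb R^3$ there are non-realizable curves of genus one [Mi, Sp]. Realizability by elliptic curves is now understood [Sp, RSW, CK].
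- In higher genus there are obstructions [Ka, Ko] and criteria for special graphs [JR, LNR]. No general criterion is known.
- Arbitrary tropical curves have been lifted in weaker senses: to maps to an Artin fan [Ra], and to harmonic amoebas [La].

We prove that every obstruction disappears when the weights are scaled.

**Theorem.** *Let $K$ be any algebraically closed, nontrivially valued field, and let $\Gamma\subset\mathbb R^n$ be a connected tropical curve. There are an irreducible curve $C\subset(K^*)^n$ and a rational number $\lambda>0$ such that $\operatorname{Trop}(C)$ is $\Gamma$ with all weights multiplied by $\lambda$.*

There is no hypothesis on genus, valence, $n$, or characteristic. Tropicalizations of irreducible varieties are connected [CP], so we obtain the set-theoretic image of tropicalization in dimension one.

**Corollary.** *A subset of $\mathbb R^n$ is the tropicalization of an irreducible curve if and only if it is the support of a connected tropical curve.*

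The factor $\lambda$ is needed because of the genus-one examples; we give no bound on it. The analogue for surfaces is false [BH]. So is the relative analogue: for the cubic in [BG, §4] with edge lengths $q,q'$, the necessary condition $q=2q'$ is unchanged by scaling the weights.

In positive residue characteristic the proof is a short torsion argument in the spirit of Rumely [Ru]. In residue characteristic zero we glue the curve from partial lifts, by induction on the number of vertices. As with the combs of [GHS], auxiliary curves are attached to remove obstructions.

## 2. Reductions and positive residue characteristic

A *balanced graph* $G$ is a finite connected graph with bounded *edges* $e$ of lengths $\ell_e>0$, unbounded *legs*, and a map $\iota:G\to N_{\mathbb R}$, where $N$ is a finite-dimensional $\mathbb Q$-vector space. A *flag* $i$ is a leg, or an edge directed away from one of its vertices. We require that $\iota$ have constant derivative $u_i\in N\setminus 0$ along each flag, and that $\sum u_i=0$ at each vertex. For $\Gamma$, take $u_i$ to be the weight times the primitive direction.

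We may assume that the $u_i$ span $N$. By the maximum principle, the leg vectors then span $N$. Fix *basis legs* $1,\dots,n$ whose vectors form a basis.

A piecewise linear map $\pi$ from a Berkovich curve to $G$ is *harmonic* if, at every point $x$, the total slope of the directions mapping to a given direction at $\pi(x)$ is independent of that direction. A *lift* of $G$ is a smooth projective curve $X$ with $f\in N\otimes K(X)^*$ such that $\operatorname{val}f=\iota\circ\pi$, where $\pi$ is harmonic and nonconstant on each component.

**A lift proves the theorem.** Take one component, and pass to a finite cover on which the roots occurring in $f$ exist. Then $f$ is a rational map to the torus. Tropical multiplicities are sums of expansion factors [BPR], and a harmonic map to a connected graph has constant degree. So the image curve tropicalizes to a multiple of $\Gamma$.

**We may change the field.** For curves of given degree, irreducibility and the equality $\operatorname{Trop}(C)=\lambda\Gamma$ are first-order conditions on the coefficients of the equations. (Multiplicities are intersection numbers with translates of subtori.) By Robinson's model completeness theorem for algebraically closed valued fields, the theorem passes up and down extensions of nontrivially valued algebraically closed fields over which $\Gamma$ is defined.

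**Residue characteristic $p>0$.** Adjoin to the prime field finitely many elements with rationally independent valuations (independent also of $\operatorname{val}p$ in mixed characteristic), and take the completed algebraic closure. In this way we may assume that $K$ is complete with residue field $\overline{\mathbb F}_p$.

Choose a Mumford curve $X$ of genus $g$, with marked points $p_i$, whose skeleton is $G$. Put $\xi=\sum_{\rm legs}u_i\otimes[p_i]$. Its coordinates retract to principal divisors on the bounded part of $G$. By [BR], classes with this property lie in the subgroup $J^0=(\mathcal O^*)^g$ of the Jacobian. Every $\eta\in J^0$ satisfies $m!\,\eta\to0$.

Let $D_i$ be the open disc corresponding to leg $i$. The classes $[E-gp_i]$, with $E$ effective of degree $g$ in $D_i$, contain a coset of an open subgroup of $J^0$. Adding $m!$ such classes, we find an open subgroup $U$ with the following property. For all large $M$ and all $i$, every element of $U$ is $[E_i-Mp_i]$ for an effective divisor $E_i$ of degree $M$ in $D_i$.

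For large divisible $M$ we have $M\xi\in\sum u_i\otimes U$. So we can choose the $E_i$ with $\sum u_i\otimes E_i=\operatorname{div}\varphi$ principal. By the slope formula, a translate of $\frac1M\varphi$ is a lift. ∎

From now on the residue characteristic is zero, and we take $K=k((t^{\mathbb R}))$, the Hahn series field over an algebraically closed field $k$.

## 3. Pieces and gluing

### 3.1 Pieces

Write $T=N\otimes K^*$ additively. Since $K^*=t^{\mathbb R}\times k^*\times\exp\mathfrak m$,
$$T=N_{\mathbb R}\oplus H\oplus(N\otimes\mathfrak m),\qquad H=N\otimes k^*.$$
We call the three components *position*, *phase* and *deviation*. The *order* of a vector or series is the infimum of the valuations of its coefficients. Let $\ell$ be the least edge length of $G$.

A *piece* is a smooth projective curve $X$, possibly disconnected, with finitely many disjoint open unit discs called *ends*, and an element $f\in N\otimes\mathcal O^*(X^\circ)$. Here $X^\circ$ is the complement of slightly smaller closed discs. We require two conditions.

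1. Each end has a *type*, which is a flag $i$. In its coordinate $s$,
$$f=u_i\otimes x+c+\alpha(s)+u_i\,p(1/s).$$
Here $x=\prod(s-c_\nu)^{w_\nu}$ has its roots in the disc and positive rational exponents, with sum the *weight* of the end. Also $c\in T$ and $\alpha\in N\otimes s\mathcal O[[s]]$. The principal part $p$ has positive order, and is zero unless $i$ is a basis leg.
2. Off the ends, $\operatorname{val}f=\iota\circ\pi$. The map $\pi$ is harmonic when each end counts as a direction along its type, with slope equal to its weight.

An end *starts* at the image of its boundary point. Ends over legs start at the vertex of the leg. The other ends are called *loose*. A loose end can always be subdivided into smaller discs containing its roots.

The *value* at a point of a loose end is the phase and deviation of $f-u_i\otimes x$, modulo $u_i\otimes K^*$. Values at other points over an edge are defined likewise, using $f$. The phase is constant on each end. An end is *simple* if $x=s^w$, and its value is then the value at $s=0$.

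A piece has *law* $\rho$, a finitely supported rational probability measure on $H$, if for each type $i$ the weighted distribution of phases of the ends of that type is a multiple of the image of $\rho$ modulo $u_i$. A piece is *even* if $\pi$ has the same degree over all vertices. In an even piece with a law, the loose ends of the two opposite types on an edge have the same weighted distribution of phases.

A "random" piece means a finite disjoint union, with multiplicities proportional to the probabilities.

We prove the following by induction on the number of vertices.

**Proposition.** *Every balanced graph has a piece with no loose ends, with all $p=0$, and with a law $\rho$. It can be chosen so that every $r\in\operatorname{supp}\rho$ is the phase of some $K$-point over the midpoint of each edge.*

By GAGA such a piece is a lift, so the Proposition implies the theorem.

### 3.2 Corrections

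*Ports* are disjoint open discs with coordinates, each either contained in a loose end or disjoint from all ends. Some ports are declared *active*; the others are *passive*.

A *correction* is $\zeta=\sum_{j=1}^n u_j\zeta_j$, where $\zeta_j$ is analytic except for singularities in the ports and poles in the ends of leg $j$. Its order is the infimum of its valuation off those discs. A correction of positive order may be added to $f$ without changing positions or phases. In each application the poles at the legs are bounded by a fixed divisor.

The *basic problem* is to find a correction with prescribed principal parts at all ports and prescribed constant terms at the active ports. A linear problem has *loss* $A\ge0$ if it always has a solution whose order is at least the order of the data minus $A$. Our problems split into scalar problems for the $\zeta_j$.

**Lemma 1.** *Let $\zeta$ be a function on a connected projective curve, with singularities only in finitely many disjoint open discs. If its principal parts have order $\ge b$, then off those discs $\zeta$ is a constant plus a function of order $\ge b$.*

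*Proof.* Otherwise, subtract the value at a point and rescale. We get a function of supremum norm one whose principal parts have positive order. Take a semistable model in which the discs are residue discs. The reduction is regular on the whole special fibre, hence constant, and it vanishes at a point. This is a contradiction. ∎

This has three consequences.

- A rational component with at most one active port has loss $0$.
- Replacing a passive port by several passive subdiscs does not increase the loss.
- A component having ends on all basis legs has finite loss, even if linear terms are also prescribed at the active ports. Indeed, the obstruction lies in the finite-dimensional space $H^1(X,\mathcal O(-2\sum q))$, where $q$ runs over the centres of the active ports. This space is spanned by principal parts at any one further point.

To *glue* two ports with coordinates $s,s'$, choose $\tau$ with $\operatorname{val}\tau>0$, remove $|s|\le|\tau|$ and $|s'|\le|\tau|$, and impose $ss'=\tau$. The *discrepancy* of a function at this pair has three parts:

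- the difference of its constant terms;
- at each of the two ports, its principal part minus the positive-degree part at the other port, transported by $ss'=\tau$.

In the *decoupled problem* we prescribe all principal parts, the differences of constant terms at the pairs, and the constant terms at unpaired active ports.

**Lemma 2.** *Suppose the decoupled problem has loss $A$, and $\operatorname{val}\tau>A$ for all pairs. Then one can prescribe the discrepancies, together with the data at the unpaired ports, with loss $A$. In particular, the glued curve has loss $A$. If $f$ has discrepancy of order $\ge A+b$ with $b>0$, then $f$ glues after a correction of order $\ge b$.*

*Proof.* The transported parts of $\zeta$ have order at least $\operatorname{ord}\zeta+\operatorname{val}\tau$. So solving the decoupled problem leaves an error whose order exceeds that of the data by at least $\min\operatorname{val}\tau-A$. Iterate. ∎

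If every pair joins a passive port of $X_1$ to an active port of $X_2$, and these have losses $A_1,A_2$, then the decoupled problem has loss $A_1+A_2$. One solves first on $X_1$ and then on $X_2$.

We mostly glue two simple loose ends of weight $\varepsilon$ and opposite types, facing each other at distance $\delta$ on an edge. If their values agree, their constants satisfy $c'-c=\varepsilon u_i\otimes\tau$ for some $\tau$ of valuation $\delta/\varepsilon$. If the values agree to order $b$, we similarly obtain a discrepancy of order at least $\min(b,\delta/\varepsilon)$.

**Lemma 3.** *A piece without loose ends can be modified so that all $p=0$, without changing phases or weights.*

*Proof.* Treat each basis leg $j$ and each component separately. Centre each end of leg $j$ at a root. Measure orders on a slightly smaller circle, on which $p$ still has positive order.

The classes in $H^1(X,\mathcal O)$ of the normalized monomials $s^{-m}$ span that space and tend to zero. Hence there is an $m_0$ such that every system of principal parts has the same class as one of degree $\le m_0$ and no smaller order.

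Let $\theta>0$ be rational, so $\operatorname{val}\theta=0$. Successive approximation gives, for each end, a polynomial $P(1/s)$ of degree $\le m_0$, with constant term $1$ and $P-1$ of positive order, such that the system $\log P-p/\theta$ has class zero. It is therefore the system of principal parts of a function $\psi$, which by Lemma 1 may be taken of positive order.

Add $\theta u_j\psi$ to $f$. This removes $p$ and replaces $x$ by $xP(1/s)^\theta$. For small $\theta$ all exponents remain positive. ∎

### 3.3 Gates

A *gate* is a pair of simple loose ends of opposite types, with equal weights and equal values, both starting at the midpoint of an edge.

**Lemma 4.** *Suppose the active ports of a piece $X$ lie over midpoints of edges and are disjoint from the ends. Suppose $X$ has loss $A$ when linear terms are also prescribed there. Let $b>0$ and $\varepsilon\in\mathbb Q_{>0}$. One can join two copies of $X$ so that each active port is replaced by a gate of weight $\varepsilon$, with the value of the centre of that port. The change to $f$ on the two copies has order $\ge b$. With the gate ends active, the result has loss $4A+b$.*

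*Proof.* Write $f=c+\alpha(s)$ on the port, and let $u$ be the vector of the edge. Take a line with coordinate $x$ and function $c+\varepsilon u\otimes x$. Its ends are the residue discs at $0$ and $\infty$.

Put $y=(x-1)/(x+1)$, $L=2A+b$ and $\tau=t^L$. Glue the first copy by $s=\tau/y$ and the second by $s=-\tau y$. Apply Lemma 2 with the end $x=0$ active. The correction has order $\ge L-A$. On the line, the new function is
$$\text{constant}+\varepsilon u\otimes x+\alpha(\tau/y)+\alpha(-\tau y)$$
up to order $2L-A$. So its values at the two ends, where $y=\mp1$, agree to order $2L-A$.

To control their difference, take $1+1/y$ on the line. On the two copies take functions with $1$-jets $1+s/\tau$ and $1$. These have order $\ge-L-A$, and the discrepancy has order $\ge L-A$. Lemma 2 removes it by a correction of order $\ge b$. By iteration, the differences at all gates can be prescribed with loss $L+A$.

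The total loss is thus $L+2A=4A+b$. Making the two values exactly equal costs a correction of order at least $(2L-A)-(L+A)=b$. ∎

## 4. Building blocks

### 4.1 Stars

For each vertex $v$, fix a subset of $k$ with one more element than there are flags at $v$. A *labelling* $\sigma$ names its elements $p_0$ and $p_i$, one for each flag $i$. The *star* is the line with function $t^{\iota(v)}+F_\sigma$, where
$$F_\sigma(z)=\sum_i u_i\otimes(z-p_i).$$
Its ends are the residue discs of the $p_i$.

Let $\sigma^i$ be $\sigma$ with the labels $0$ and $i$ exchanged. The key observation is:

> **Exchange.** The functions $F_\sigma$ and $F_{\sigma^i}$ agree modulo $u_i$, and the point $p_i$ of $\sigma$ is the point $p_0$ of $\sigma^i$.

Hence a star with uniformly random labelling has a law $\rho_v$, namely the distribution of $F_\sigma(p_0)$. This proves the Proposition for graphs with one vertex.

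Now let $G$ have at least two vertices, and assume the Proposition for graphs with fewer. Replace each edge by two parallel edges with half the vector and twice the length. The Proposition for this graph implies it for $G$, so we may assume that **$G$ has no bridges**. Put
$$a=\ell/8,\qquad \rho_0=\text{the convolution of all the }\rho_v.$$

### 4.2 The reservoir

The reservoir is a large piece with proportionally few loose ends.

**Lemma 5.** *There are constants $A_0,D$, depending only on $G$, with the following property. Fix $b$, and fix a function $x$ as in §3.1, of weight one and with roots of valuation $\ge a$. For every $d\ge1$ there is an even piece $F$ with law $\rho_0$ and degree at least $d^D$ such that:*

1. *It has $O(d^{D-1})$ loose ends. They start at vertices, use the given $x$, and have deviations of order $\ge a$ at the roots.*
2. *For each edge $e$, each $r\in\operatorname{supp}\rho_0$ and each $\gamma\in\{1,\dots,d\}^D$, there is an active port over the midpoint of $e$. Its centre has value $r+\kappa_{e,r}+\lambda(\gamma)$ to order $b$, where $\kappa_{e,r}$ and $\lambda(\gamma)$ are deviations of order $\ge a$.*
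3. *It has loss $A_0$, with linear terms prescribed at the active ports.*

*Proof.* **The graph.** Let $\sigma=(\sigma_v)$ run over labellings of all vertices, and put $\Phi(\sigma)=\sum_vF_{\sigma_v}(p_0)$. To $(v,\sigma)$ assign the star with labelling $\sigma_v$, translated by $\sum_{v'\ne v}F_{\sigma_{v'}}(p_0)$. Its end $i$ has phase $\Phi(\sigma^i)$.

For an edge with flags $i$ at $v$ and $i'$ at $v'$, join $(v,\sigma)$ to $(v',\sigma^{ii'})$. The two ends have equal values. Subdivide this edge at its midpoint, and assign to the midpoint a line with function $c+u_i\otimes z$, where $c$ has phase $\Phi(\sigma^i)$.

Let the resulting graph have $D$ edges, oriented using an orientation of $G$. Choose a gluing parameter for each. Take the $\mathbb Z^D$-cover in which the $m$-th edge increases the $m$-th coordinate by one. Take the subgraph induced on the box $\{1,\dots,d\}^D$. At each missing edge, attach the corresponding branch of the universal cover, truncated at the first stars of depth $\ge R$. Here $R$ is large and independent of $d$.

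Use the given $x$ at all remaining loose ends. The active ports are the residue discs $z=1$ on the midpoint lines in the box.

Permuting the points of the stars preserves this graph, so the labellings of ends of any given type are equidistributed. This gives the law $\rho_0$. Adding $O(d^{D-1})$ isolated stars makes the piece even.

**The loss.** Consider a component of the glued curve that contains box vertices. By Serre duality, the obstructions are residue pairings with differentials $\omega$ having at most double poles at the centres of the active ports.

Let $\phi$ be the valuation of $\omega/dz$ at the Gauss point of each line, normalized so that $\min\phi=0$. The minimum is attained in the box, because each attached tree is a disc on which $\omega$ is regular. Along an edge, $\phi$ extends to a concave function. Its initial slope is one plus the order of the reduction of $\omega$ at the corresponding point.

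Since $\phi\ge0$, every such slope at a vertex $y$ is at least $-2\phi(y)/\ell$. The reduced differential has degree $-2$, and its only other possible pole has order at most two. So all its orders are at most $C(1+\phi(y))$, where $C$ depends only on $G$. A bound of the same form follows for $\phi$ at the neighbours of $y$.

Every box vertex is within bounded distance of an end of leg $j$. Therefore one of the first $C'$ Taylor coefficients of $\omega$, at some end of leg $j$, has valuation at most $A_0$. Here $C'$ and $A_0$ depend only on $G$. By linear duality, the obstruction from data of order $0$ is cancelled by principal parts of order $\ge-A_0$ at those ends. This also applies to data consisting of constant discrepancies on the edges.

The resulting solution may be taken of order $\ge-A_0$. Its nonconstant part on each line satisfies this bound by Lemma 1, because transport across an edge raises orders. The constants on adjacent lines then differ by terms with the same bound.

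**The function.** First glue $f$ while ignoring constant terms. Use the iteration of Lemma 2 on the separate lines, normalizing each correction at a fixed point. The $m$-th term has order $\ge m\ell/2$ and depends only on the lines within distance $m$.

So, to order $(R-1)\ell/2$, the remaining constant discrepancy on a box edge depends only on its index in $\{1,\dots,D\}$. Cancel these discrepancies by adding a linear function $\lambda(\gamma)$ on the box and suitable constants on the trees. Remove what remains with loss $A_0$. For large $R$, this gives (1) and (2). ∎

### 4.3 Absorbers

An absorber can take up an arbitrary deviation at some of its ends while all its other ends stay matched.

**Lemma 6.** *Fix a flag $i_0$ on an edge, a number $B>0$, and a rational $w\in(0,1]$. There is a finite set $S\subset H$ with the following property. For every $r\in S$ and every sufficiently divisible integer $1/\varepsilon$, there is a piece with rational components, carrying corrections $\zeta_g$ that are regular in the loose ends and linear in $g\in N\otimes K$, such that:*

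1. *$\operatorname{ord}\zeta_g\ge\operatorname{ord}g-a/2$.*
2. *All loose ends are simple of weight $\varepsilon$, start within $\ell/4$ of their vertices, and have phases in $S$.*
3. *There are $w/\varepsilon$ ends of type $i_0$ with value $r$ and $\zeta_g=g$. There are as many of the opposite type with value $r$ and $\zeta_g=0$.*
4. *The other loose ends form pairs of opposite types, with equal values and equal $\zeta_g$.*
5. *The weighted phase distributions on the legs are the images of one signed measure supported in $S$.*

*In (3) and (4), equalities of values hold to order $B$. Equalities for $\zeta_g$ hold at the centres, to order $B+\operatorname{ord}g-a/2$.*

*Proof.* **Trees of stars.** Let $v_0$ be the vertex of $i_0$. Choose a spanning tree $\Theta$ avoiding the edge of $i_0$, and a large integer $W$. In this proof the ends of a star have weight $W$, except that $i_0$ is replaced by two ends of weights $w$ and $W-w$. Write $W_i$ for these weights, and $s_{y,i}=z_y-p_i$ for the coordinate at the point $p_i$ of the star at $y$.

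Fix polynomials $\psi_1,\dots,\psi_n$ of order $\ge-a/2$, to be chosen at the end. A *marked value* records a value to order $B$ together with the linear map $g\mapsto\zeta_g$ at that point. It is represented in the group
$$\mathcal M=H\oplus\big(N\otimes\mathfrak m/t^B\big)\oplus\operatorname{End}_K(N\otimes K).$$
On an end of type $i$, only the first two summands are taken modulo $u_i$.

For a subtree $U\subset\Theta$, a *shift* is a family $(h_v)_{v\in U}$ in $\mathcal M$ with $h_v-h_{v'}\in u_e\otimes k^*$ for each edge $e=vv'$ of $U$. Its linear part is required to have order $\ge-a/2$.

Fix a large integer $m$. Given labellings and $m$-th roots of unity $\eta_e$, glue the stars of $U$ by $ss'=\eta_eb_et^{\ell_e/W}$. The result is $\mathbb P^1$, and all the $z_y$ are Möbius coordinates on it. For suitable $b_e\in k^*$, depending only on $h_v-h_{v'}$, the function
$$f=t^{\iota(v)}+h_v+\sum_{y\in U}\ \sum_{\substack{i\text{ at }y,\ \text{not pointing}\\ \text{towards }v\text{ in }U}}W_iu_i\otimes s_{y,i}\tag{1}$$
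is independent of $v$. For $g=\sum g_ju_j$, let $\zeta_g$ be the linear part of $h$ applied to $g$, plus $\sum g_ju_j\psi_j(1/s_{y,j})$. The sum is over the basis legs $j$ at vertices $y\in U$.

Put $\delta=\ell/(8W)$ and assume $m\delta\ge B$. To *spread* a loose end by $\mu$ means to replace $s$ in (1) by $\prod(s-c)^{\mu(c)}$. Here $\mu$ is a finitely supported rational probability measure on $\{\operatorname{val}c\ge\delta\}$, invariant under the $m$-th roots of unity. Invariance ensures that spreading changes no marked value outside that end.

Call $\mu$ *admissible* if
$$W\sum_{c'}\mu(c')\min(\operatorname{val}(c-c'),B)<\ell/4\quad\text{for all }c.$$
For large $m$, the uniform measure $\mu_0$ on the orbit of $t^\delta$ is admissible. Admissibility survives small changes of the masses, including the addition of new orbits. A *member* is one of these pieces with all its loose ends spread admissibly.

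**Boundaries.** The *boundary* of a union of members records two things:

- on each edge, the signed weighted sum of the marked values at the roots of its loose ends, the two types having opposite signs;
- on each leg, the weighted sum of phases.

For a measure $\xi$ on $\mathcal M$, let $\partial_v\xi$ be the element obtained by placing $\xi$ on every flag at $v$.

By exchange, a random star at $v$, spread by $\mu_0$ and with $\zeta_g=0$, has mean boundary $W\partial_v\nu_v$. Here $\nu_v$ is the distribution of the marked value at $p_0+c$, with $c$ distributed by $\mu_0$. Let $\nu$ be the convolution of the $\nu_v$.

Let $S_v$ be the set of phases at the point $p_0$ of the star at $v$, over all labellings of $\Theta$ with zero shift. For an edge $e=vv'$ of $\Theta$, exchange at both vertices shows that $S_v=S_{v'}$ modulo $u_e$. Choose finite sets $C_e\subset u_e\otimes k^*$, containing $0$, with $S_v\subset S_{v'}+C_e$ and $S_{v'}\subset S_v+C_e$. Put
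$$S'=S_{v_0}+\sum_eC_e,\qquad S=S'+\{\text{phases of atoms of }\nu\}.$$

Call a shift *allowed* if all phases at the points $p_0$ lie in $S'$, for all labellings. Every element $r_0+\sum\beta_e$ of $S'$ occurs at $v_0$ for an allowed shift on $\Theta$: take $h_v$ to be the sum of the $\beta_e$ over the edges not between $v_0$ and $v$.

We work modulo the elements $\sum_v\partial_v\xi$, for signed measures $\xi$ with phases in $S$. These are supported on the legs. Let $\mathcal C$ be the monoid of boundaries of unions of members whose phases lie in $S$, allowing any choices of the $\psi_j$. Call $\beta$ *null* if positive multiples of both $\beta$ and $-\beta$ lie in $\mathcal C$. Null elements form a $\mathbb Q$-vector space.

If $h$ has phase in $S'$, translates of random stars realize a multiple of each $\partial_v([h]*\nu)$. These elements sum to zero over $v$, so each of them is null.

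**Claim.** *Take a subtree $U$, an allowed shift, and an admissible $\mu$ used at all loose ends. Choose the labellings and the $\eta_e$ uniformly, and translate by an independent $\nu$-distributed element. Then the mean boundary is null.*

We first note what the Claim gives for a fixed $U$. Each member that occurs belongs to a union with zero boundary. Let $P(\mu)$ denote the contribution of one of its ends when spread by $\mu$. Then:

$(\dagger)$ *For any two invariant probability measures $\mu_1,\mu_2$ as above, admissible or not, every rational multiple of $P(\mu_1)-P(\mu_2)$ lies in $\mathcal C$.*

To see this, apply the Claim with an admissible $\mu$ that dominates small multiples of $\mu_1$ and $\mu_2$. In a union with zero boundary, change this one end to $\mu+\theta(\mu_1-\mu_2)$. Any small rational $\theta$ of either sign is permitted, and we may add such unions.

We prove the Claim by induction on $U$. Let $\xi_v$ be the distribution of the marked value at $p_0+c$ on the star at $v$, with $c$ distributed by $\mu$. Exchanging the label $0$ with that of a loose end or a leg does not affect the gluing. So, before convolution with $\nu$, the mean boundary is
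$$W\Big(\sum_{v\in U}\partial_v\xi_v-\sum_{e=vv'\subset U}(\xi_v-\xi_{v'})_e\Big),$$
where $(\cdot)_e$ places a measure on the flag from $v$ to $v'$. After convolution with $\nu$, the first sum is null.

For a term of the second sum, cut $U$ at $e$ into subtrees $U_1\ni v$ and $U_2\ni v'$. Let $Y_1(s)$ and $Y_2(s')$ be the marked values in their two new loose ends. By (1), the marked value at $p_0+c$ on the star at $v'$ is, modulo $u_e$,
$$Y_1(s)+Y_2'-h_v.$$
Here $Y_2'$ is the marked value at that point for $U_2$ alone. By exchange, it has the distribution of $Y_2(c)$.

Condition on $c$ and on the data of $U_2$. As $\eta_e$ varies, $s$ runs uniformly through an orbit of points of valuation $\ell_e/W\ge\delta$. Translating $U_1$ by $Y_2'-h_v$ gives, modulo $u_e$, an allowed shift. Indeed, we can lift the translation so that the phases on $U_1$ are those in $U$ after exchanging the labels $0$ and $e$ at $v'$.

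So $(\dagger)$ for $U_1$ lets us replace the orbit by $\mu$. After convolution with $\nu$, and modulo null elements, $(\xi_{v'})_e$ is therefore the distribution of
$$Y_1(c_1)+Y_2(c_2)-h_v,$$
with $c_1,c_2$ independent and distributed by $\mu$. This expression is symmetric in $v$ and $v'$. The Claim follows.

**Conclusion.** Given $r\in S$, choose a member on $\Theta$, of the kind in the Claim, whose end of weight $w$ has value $r$ at its centre. Choose $\psi_j$ so that $\psi_j(1/s_{y,j})$ is $1$ at this centre and $0$ at the centres of all other loose ends. The interpolation nodes are integral, and their differences have valuation at most $\sum\ell_e/W$. So $\operatorname{ord}\psi_j\ge-a/2$, provided $W$ is large in terms of $G$.

Take a union with zero boundary that contains this member with $\psi=0$. Replace one copy of it by the member with the chosen $\psi$. By $(\dagger)$, with $\mu_2$ the point mass at $0$, we can add further members to cancel the effects of spreading in the old and the new copy. The boundary is now exactly
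$$w\big([r,\mathrm{id}]-[r,0]\big)\quad\text{on the flag }i_0.$$

Finally, replace each root $c$ by roots $c+t^B\kappa$ of weight $\varepsilon$, with general $\kappa\in k$. Subdivide the ends into open discs of radius $|t^B|$ about these roots. Admissibility gives (2), and the boundary gives (3), (4) and (5). ∎

### 4.4 Relays

Relays are built from lifts of smaller graphs. We first need two operations on loose ends.

**Lemma 7.** *Let $X$ be a piece with law $\rho$ whose ends start at vertices, and let $i$ be a flag from $v$ to $v'$.*

1. *By changing $f$ on copies of $X$, one can continue all ends of type $i$ through stars at $v'$. All old phases are translated by one random element, with some distribution $\rho'$. The new piece has law $\rho*\rho'$.*
2. *For large divisible $M$, one can replace the ends of type $i$ by simple ends of weight $1/M$ starting at distance $\ell/4$ from $v$. Their values are old values at that distance. The change to $f$ off the old ends has order tending to infinity with $M$.*

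*Proof.* Let $\delta$ be the length of the edge in (1), and let $\delta=\ell/4$ in (2). On each end of type $i$, rescale $x$ so that $\operatorname{val}x=0$ at distance $\delta$ from $v$.

The principal parts of $x^{-M}$ have order $\ge M\delta$. As after Lemma 1, we can add poles of bounded degree at the roots to obtain a rational function $h$ with these principal parts. It has order $\ge M\delta-C$ off these ends, with $C$ independent of $M$. So as $M\to\infty$, we have $hx^M\to1$ uniformly on the parts of these ends at distance $\ge\delta/2$ from $v$, and $h\to0$ uniformly elsewhere.

For (2), add $\frac1Mu_i\otimes(1-\kappa h)$ with general $\kappa\in k^*$. The new ends are the discs $|1-\kappa h|<1$.

For (1), let $i'$ be the opposite flag, choose a random labelling at $v'$, and put $z=p_{i'}+(p_{i'}-p_0)h$. Add
$$\tfrac1M\big(u_i\otimes h+F_\sigma(z)\big)$$
to $f$. Where $h$ is small, this translates the phase by $\frac1MF_{\sigma^{i'}}(p_0)$. Further along the old ends, $f$ becomes a unit plus the pullback of $\frac1MF_\sigma$. The new ends are the components of the preimages of the other ends of the star.

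Rescaling $x$ by $k^*$ changes the phase of that unit by any element of $u_i\otimes k^*$. Choose these rescalings at random, independently of $\sigma$, so that the weighted distribution of these phases in $H$ is $\rho$. Then both old and new ends have law $\rho*\rho'$, where $\rho'$ is the distribution of $\frac1MF_\sigma(p_0)$. ∎

The *far part* of a loose end is the part at distance $\ge\ell/4$ from its vertex.

**Lemma 8.** *For each basis leg $j$, edge $e$ and $b>0$, there is an even piece $Z$ with a law $\rho_Z$, whose ends start at vertices, such that:*

1. *Each component is rational or has ends on all legs.*
2. *Deviations on the far parts of the loose ends have order $\ge b$.*
3. *Each $r\in\operatorname{supp}\rho_Z$ is the phase of a port $Q$ over the midpoint of $e$, on a component with all legs. The deviation at its centre has order $\ge b$.*
4. *For each such $Q$ and each $B'$, there is a rational function $\chi$ of order $\ge0$, with poles only in the ends of leg $j$. To order $B'$, it equals $1$ on $Q$ and $0$ on the far parts of all loose ends.*

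*Proof.* Let $v$ be the vertex of leg $j$. Take the component of $G\setminus v$ containing an endpoint of $e$, and regard its edges to $v$ as legs. The induction hypothesis gives a piece whose loose ends all lead to $v$. It has ports over the midpoint of $e$ with every phase in the support of its law. If $e$ leads to $v$, we take these ports inside the loose ends.

Using Lemma 7(1), continue all these ends through stars at $v$. Then continue through further stars until every component has all legs. Translate by a $\rho_0$-distributed element, and add isolated random stars to make the piece even.

For (4), consider one of the maps $z$ to a star at $v$ from the first round. Choose a polynomial in $1/(z-p_j)$ over $k$ that vanishes to high order at the incoming point $p_{i'}$, and equals $1$ to high order at every other $p_i$ with $i\ne j$. Let $\chi$ be $1$ minus the sum of these functions over the first round. Put $\chi=0$ on the isolated stars.

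The deviations in (2) and (3) have order bounded below by a positive number. Apply the automorphism $t^\gamma\mapsto t^{\Lambda\gamma}$ of $K$, and divide $f$ by the integer $\Lambda$. This preserves positions and multiplies orders by $\Lambda$. Take $\Lambda$ large. ∎

## 5. Proof of the Proposition

### Step 1. Constants

Make the following choices in order.

1. Put $b_{n+1}=a$ and $A_{n+1}=4A_0+a$.
2. For $j=n,\dots,1$, put $b_j=A_{j+1}+b_{j+1}$. For each edge $e$, choose a relay $Z_{j,e}$ by Lemma 8 with $b=b_j$. Let $A_j$ bound the losses of these relays after any one port $Q$ is turned into a gate by Lemma 4 with $b=b_j$. This bound depends neither on the weight of the gate nor on how the loose ends are split.
3. Put $A=A_1+\dots+A_{n+1}$ and $B=2A+a+1$.
4. Choose an integer $m>8B/\ell$. For each flag on an edge, take the absorbers of Lemma 6 with $w=1/m$.
5. Let $S$ be the Minkowski sum of $\operatorname{supp}\rho_0$, the supports of the laws of all the relays, and the sets from Lemma 6. By translating by the other summands, each building block can be given any prescribed phase in $S$ at its distinguished port or ends, while the phases of all its ends stay in $S$.
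6. Choose $1/\varepsilon$ large and divisible, with $\ell/(4\varepsilon)>B+b_1$. Split the loose ends of the relays into simple ends of weight $\varepsilon$ by Lemma 7(2), with changes of order $\ge b_1$.

For the reservoir, take $b=b_n$ and define $x$ as follows. Start with the $m$ roots of $s^m-t^{am}$. Replace each root $c$ by a *cluster* of $1/(m\varepsilon)$ roots $c+t^B\kappa$, with distinct $\kappa\in k$, each of weight $\varepsilon$. Subdivide into simple ends. These start within $a+B/m<\ell/4$ of their vertices.

Only $d$ remains to be chosen.

### Step 2. Routers

For each edge $e$ and each $r\in S$ we build a *router* in $n$ stages. Stage $1$ is a translate of $Z_{1,e}$, equipped by Lemma 4 with a gate of weight $\varepsilon$ and value $r$. We call this gate the *input*.

Suppose stage $j<n$ has been built, with deviations of order $\ge b_j$ at its remaining loose ends. The relays are even and have laws, so these ends can be grouped into pairs of opposite types and equal phase.

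For each pair, on an edge $e'$ say, take a translate of $Z_{j+1,e'}$ with a gate of that phase and zero deviation. Move the two values of the gate to those of the pair. This needs a correction of order at least $b_j-A_{j+1}=b_{j+1}$. Glue the pair to the gate by Lemma 2, keeping the values at the input fixed. These relays form stage $j+1$.

After stage $n$ we have *output pairs* with deviations of order $\ge b_n$. There are finitely many kinds of routers, all independent of $d$.

### Step 3. Attaching the routers

For each output pair of each kind of router, take a separate translate of the reservoir. If the pair has phase $r'$, arrange that this copy has ports on the correct edge with values $r'+\lambda(\gamma)$ to order $b_n$. Add further translates so that the total law has support $S$, and every phase in $S$ occurs over every midpoint. The number of copies is independent of $d$. Lemma 4 will double them.

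Each cluster of the doubled reservoir has a type $i$ and a phase $r\in S$. Assign to it an absorber for the opposite flag and this $r$. Form three kinds of pairs of loose ends:

- an end of a cluster with an end of its absorber at which $\zeta_g=g$;
- the pairs inside each absorber, from Lemma 6(4);
- the remaining ends from Lemma 6(3), paired with each other by phase.

The last pairing is possible because those ends have the same types and phases as the ends of the reservoir.

There are $O(d^{D-1})$ pairs, and their edges and phases do not depend on any deviation. For large $d$, assign to each pair a router with that edge and phase, and a distinct $\gamma\in\{1,\dots,d\}^D$.

Translate each router by $\lambda(\gamma)$. By Lemma 4 with $b=a$, create gates at the reservoir ports corresponding to its outputs. Move their values to those of the outputs, by a correction of order at least $b_n-A_{n+1}=a$, and glue.

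Call the resulting piece $X$. Its loose ends are the inputs and the clusters. With the inputs active, $X$ has loss $A$, since we can solve successively on the stages and then on the reservoir. The values in a cluster agree to order $B$, and their deviations have order $\ge a$.

### Step 4. Moving one input

*For each router and each $j$, there is a function $\chi_j$ on $X$ of order $\ge0$, with poles only in the ends of leg $j$. To order $B$, it equals $1$ at both ends of this router's input and $0$ at all other loose ends of $X$.*

On the relays of stage $j$ of this router, use the functions of Lemma 8(4) with $B'=A+B$. Use the constant $1$ on the lines carrying their gates and on the earlier stages. Use $0$ everywhere else. The discrepancy has order $\ge A+B$, and Lemma 2 removes it.

Thus the corrections $\sum c_ju_j\chi_j$ move any input by any vector with no loss, leaving the other loose ends fixed up to a relative error of order $B$.

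### Step 5. Closing all loose ends

For a cluster with value $r+g$, add $\zeta_g$ to its absorber. This is permitted because $\operatorname{ord}\zeta_g\ge a/2$. The two ends of every pair now have equal values to order $B$. By Step 4, give the input of its router the same value, to order $B$.

We glue the two ends of each pair to the two ends of that input. All gluing parameters have valuation greater than $B$, and the discrepancy has order $\ge B$. By Lemma 2, it suffices to show that the decoupled problem has loss $2A+a<B$.

Take data of order $\ge0$ and proceed as follows.

1. Realize the principal parts on $X$ and on the absorbers. This gives a correction of order $\ge-A$.
2. Add a correction on $X$, without principal parts, that gives the input ends the constants now required. It has order $\ge-2A$. It also moves the ends of each cluster, by a common vector $\eta$ up to order $B-2A$.
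3. Add $\zeta_\eta$ on the absorber of that cluster. Up to order $B-2A-a/2$, operations 2 and 3 together have moved the two ends of each pair by the same vector. This vector has order $\ge-2A-a/2$.
4. Move each input by that vector, using Step 4.

The total correction has order $\ge-2A-a/2$. It solves the problem up to an error of order at least $B-2A-a/2>0$. Iteration gives an exact solution with the required loss. We obtain a piece without loose ends.

### Step 6. The law

The phase distributions on the legs are the images of a single signed measure supported in $S$. The reservoirs contribute at least a constant times $d^D$ at every point of $S$. The relays contribute a nonnegative measure. The absorbers contribute $O(d^{D-1})$.

For large $d$ the measure is therefore positive with support $S$, so the piece has a law with support $S$. Every phase in $S$ occurs over every midpoint, in the reservoirs. Lemma 3 makes all $p=0$. This proves the Proposition, and with it the Theorem. ∎
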